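\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathsf{D}}

\begin{document}

\title{Finite-time singularities in the covariant EPDiff$_{vol}$ equations and in ideal reduced magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that smooth solutions of the covariant EPDiff$_{vol}$ equations, for fields defined on two-dimensional Minkowski space with values in the area preserving diffeomorphisms of the torus, can break down in finite time. These are the equations of ideal reduced magnetohydrodynamics. We construct two $C^\infty$ compactly supported Alfv\'en wave packets whose collision, without any forcing, makes both the vorticity and the current unbounded. The same singularity arises from a uniform magnetic field at rest after a smooth motion of its footpoints. Geometrically, Gu's global existence theorem for wave maps in $1+1$ dimensions fails for this geodesically complete target.
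\end{abstract}

\tableofcontents

\section{Introduction}

The motions of a perfect fluid are the geodesics of the $L^2$ metric on the group of volume preserving diffeomorphisms, \cite{Ar1966}, \cite{EbMa1970}. Covariant Euler-Poincar\'e reduction, \cite{CaRaSh2000}, extends this description from curves to fields. For diffeomorphism groups it yields the strand equations of \cite{HoIvPe2012} and the \textit{covariant EPDiff and EPDiff$_{vol}$ equations} of \cite{GB2013}. The latter paper derives their Clebsch variables and, for EPDiff, solutions that are singular from the outset. It does not address whether smooth solutions stay smooth.

This question is most delicate for EPDiff$_{vol}$ on a surface, when the base is the Minkowski plane. The fields are then wave maps from $\R^{1+1}$ into the group of area preserving diffeomorphisms. Geodesics of this group are globally smooth, \cite{Wo1933}, and so are wave maps from $\R^{1+1}$ into any complete finite dimensional Riemannian manifold, \cite{Gu1980}. Neither theorem suggests a breakdown.

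The same system is a standard model of plasma physics. The Euler-Poincar\'e equation and the zero curvature condition are the momentum and induction equations of \textit{ideal reduced magnetohydrodynamics}, \cite{KaPo1974}, \cite{St1976}, written in the material variables of \cite{Ne1962}. Since \cite{vB1985} it has been a main setting for Parker's problem \cite{Pa1972} on the formation of singular currents in the solar corona; see e.g.\ \cite{ZhHuQiBh2017}. Small localized Alfv\'en waves are globally regular in incompressible magnetohydrodynamics, \cite{BaSuSu1988}, whereas simulations of strong collisions display intense current sheets, \cite{VeHoKl2017}. To our knowledge, no singularity from smooth data has been proved for the unforced reduced equations.

For the Euler equations in three dimensions, breakdown from smooth data has recently been obtained in \cite{OA2026}, see the exposition \cite{Zh2026}, and in \cite{AlBuCo2026}. These works develop the layer cascades of \cite{CoMZ2023}, \cite{CoMZ2024}, which rest on the plane waves of \cite{CrCr1986}. From them we take the general strategy: one passes from an exact solution to the next by adding a localized shear wave, amplified by the previous one and corrected to high order. Their results do not apply here, since the Euler flows contained in our system are two-dimensional.

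\medskip

The goal of the present paper is to prove that $C^\infty$ solutions do break down, with no force and no boundary (Theorem \ref{main}). Two observations make this possible. The first is an amplification mechanism specific to the field theory. Each time a strong shear passes through a certain level along a spacelike curve, a finer wave crossing that curve is integrated once and multiplied by a large factor. Many crossings thus amplify by an arbitrarily high power, and the outgoing wave can be given the shape needed to repeat the process in the other characteristic direction. The second is that each amplification takes place in a characteristic strip, which is so thin that all layers but the last two interact only weakly.

\paragraph{Plan of the paper.} In Section \ref{Sec_2} we state the theorem, pass to material variables, and fix norms and parameters. In Section \ref{Sec_3} we show how to add a short wave, governed by a scalar linear equation, to an exact solution. In Section \ref{Sec_4} we study this scalar equation and show that the amplifying configuration reproduces itself. In Section \ref{Sec_5} we pass to the limit.

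\section{Preliminaries}\label{Sec_2}

\subsection{The covariant EPDiff$_{vol}$ equations and reduced MHD}

Let $\T^2=\R^2/2\pi\mathbb{Z}^2$. For a field $\varphi:\R^2\to\operatorname{Diff}_{vol}(\T^2)$ depending on $(t,s)$, put $\mathbf u=\varphi_t\circ\varphi^{-1}$ and $\mathbf b=\varphi_s\circ\varphi^{-1}$. With the Lagrangian $\frac12\|\mathbf u\|_{L^2}^2-\frac12\|\mathbf b\|_{L^2}^2$, the covariant EPDiff$_{vol}$ equation of \cite{GB2013} and the zero curvature condition read
\begin{equation}\label{RMHD}
\begin{aligned}
&\partial_t\mathbf u-\partial_s\mathbf b+\mathbf u\cdot\nabla\mathbf u-\mathbf b\cdot\nabla\mathbf b=-\nabla p,\qquad \dv\mathbf u=\dv\mathbf b=0,\\
&\partial_t\mathbf b-\partial_s\mathbf u+\mathbf u\cdot\nabla\mathbf b-\mathbf b\cdot\nabla\mathbf u=0,
\end{aligned}
\end{equation}
where $\nabla$ acts on $\T^2$. In reduced magnetohydrodynamics, $s$ is the coordinate along a strong guide field, $\mathbf u$ and $\mathbf b$ are the transverse velocity and magnetic field, and $\curl\mathbf b$ is the current. The Els\"asser fields $z^\pm=\mathbf u\pm\mathbf b$ satisfy
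\begin{equation}\label{Elsasser}
(\partial_t\mp\partial_s)z^\pm+z^\mp\cdot\nabla z^\pm=-\nabla p .
\end{equation}

\begin{theorem}[Breakdown of smooth solutions]\label{main}
For every $T>0$ there is a solution of \eqref{RMHD}, of class $C^\infty$ on $\{t\le T,\ (t,s)\ne(T,0)\}\times\T^2$, with the following properties.
\begin{itemize}
\item[\rm (1)] $z^\pm$ is bounded, and vanishes unless $0\le t\pm s\le T$. In particular, the data at $t=0$ belong to $C_c^\infty(\R\times\T^2)$.
\item[\rm (2)] There are points $(t_n,s_n)\to(T,0)$, with $t_n<T$, such that
\[
|\curl\mathbf u(t_n,s_n,0)|\to\infty\quad\text{and}\quad|\curl\mathbf b(t_n,s_n,0)|\to\infty .
\]
\end{itemize}
\end{theorem}

\begin{remark}{\rm
\textbf{(1)} Smooth solutions are unique by the usual $L^2$ estimate, so the Cauchy problem with these data has no smooth solution on $[0,T]$. The support property lets one regard the solution as periodic in $s$ as well.\\
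\textbf{(2)} If $z^\pm(t,s)$ is a solution, so is $\epsilon z^\pm(\epsilon t,\epsilon s)$. The data can therefore be taken arbitrarily small in any given $H^m(\R\times\T^2)$.\\
\textbf{(3)} In the slab $|s|\le T$ the solution vanishes for $t\le-T$, and its values on the plates $s=\pm T$ vanish for $0\le t\le T$. Thus a smooth footpoint motion of finite duration, applied to the uniform field at rest, produces an infinite current. This is a dynamical statement. We claim nothing about Parker's conjecture on equilibria, about solutions independent of $s$, or about the stability of the singularity.}
\end{remark}

\subsection{Material description}

We use the characteristic coordinates $\xi=(t+s)/2$ and $\eta=(t-s)/2$, labels $a\in\T^2$, and the notations $F=\nabla_a\varphi$ and $\{X,Z\}=\partial_{a_1}X\,\partial_{a_2}Z-\partial_{a_2}X\,\partial_{a_1}Z$. For $\R^2$-valued $X,Z$ define the symmetric bilinear operator
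\[
\B(X,Z)=\Big(\{X^1,Z^2\}+\{Z^1,X^2\},\ \sum_{i}\big(\{X^i,Z^i_{\xi\eta}\}+\{Z^i,X^i_{\xi\eta}\}\big)\Big)
\]
and set
\[
\mathcal F(\varphi)=\tfrac12\B(\varphi,\varphi)-(1,0)=\big(\det F-1,\,-\curl(F^T\varphi_{\xi\eta})\big).
\]
A \textit{quadrant} is a set $Q=(-\infty,\bar\xi]\times(-\infty,\bar\eta]$ with $0<\bar\xi,\bar\eta\le3$. All fields on a quadrant are taken smooth, independent of $\xi$ for $\xi\le0$, and independent of $\eta$ for $\eta\le0$. By a \textit{solution} we mean a map $\varphi$ such that $\varphi-a$ is periodic and odd in $a$, and $\mathcal F(\varphi)=0$.

Such a map is a covering of degree one, hence an area preserving diffeomorphism, and it fixes $a=0$. The field $F^T\varphi_{\xi\eta}$ is odd and curl free, hence a gradient, so that $\varphi_{\xi\eta}=-\nabla p\circ\varphi$. It follows that $z^+=\varphi_\xi\circ\varphi^{-1}$ and $z^-=\varphi_\eta\circ\varphi^{-1}$ solve \eqref{Elsasser}. The equation $\mathcal F(\varphi)=0$ is invariant under the exchange of $\xi$ and $\eta$ and under reparametrizations of each of them.

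For any $\varphi$ and any vector field $v$, a direct computation gives
\begin{equation}\label{lin}
\B(\varphi,Fv)=\mathcal L_Fv+\big(\dv(\mathcal F_1(\varphi)v),\dv(\mathcal F_2(\varphi)v)\big),
\end{equation}
where
\[
\mathcal L_Fv=\Big(\dv v,\,-\curl\big(F^T(Fv_{\xi\eta}+F_\xi v_\eta+F_\eta v_\xi)\big)\Big).
\]
We write $\D v=(v,v_\xi,v_\eta,v_{\xi\eta})$.

Given a solution $\varphi$ and a unit vector $\tau$, we put $\nu=\tau^\perp$ (rotation by $\pi/2$) and define, at $a=0$,
\begin{equation}\label{mVe}
m=|F\tau|,\qquad e=F\tau/m,\qquad V=m_{\xi\eta}/m .
\end{equation}
We call $V$ the \textit{potential} of $(\varphi,\tau)$. The amplitude of a short wave with wave vector along $\nu$ will obey $g_{\xi\eta}=Vg$.

\subsection{Gevrey norms}

We use the base norms
\[
|f|_\infty=\sup|f|,\qquad |f|_2=\sup_Q\|f\|_{L^2(\T^2)},\qquad |f|_W=\sup|f|/W,
\]
where $W$ is a positive function of $\xi$. Given at most five commuting constant derivations $\partial_i$ and radii $\rho=(\rho_i)$, put
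\[
\|f\|_{*,\rho}=\sum_\alpha\frac{\rho^\alpha}{(\alpha!)^2}|\partial^\alpha f|_*,\qquad [f]_\rho=\|f\|_{\infty,\rho}-|f|_\infty .
\]
The following properties are elementary.
\begin{itemize}
\item[(G1)] $\|fg\|_{*,\rho}\le\|f\|_{\infty,\rho}\|g\|_{*,\rho}$.
\item[(G2)] $\|\partial_if\|_{*,(1-\kappa)\rho}\le C\kappa^{-2}\rho_i^{-1}\|f\|_{*,\rho}$ for $0<\kappa\le\frac12$. With the Sobolev embedding, this also bounds $\|f\|_{\infty,(1-\kappa)\rho}$ by $\|f\|_{2,\rho}$, up to a fixed power of $(\kappa\min\rho_i)^{-1}$.
\item[(G3)] $[f]_{\kappa\rho}\le\kappa\|f\|_{\infty,\rho}$ for $\kappa\le1$.
\item[(G4)] If $\partial'_j=\sum_ic_{ji}\partial_i$ and $\sum_j\rho'_j|c_{ji}|\le\rho_i/5$ for all $i$, then the norm built on the $\partial'_j$ with radii $\rho'$ is at most $\|f\|_{*,\rho}$.
\end{itemize}
For (G4), use the multinomial formula and $\alpha!\le|\alpha|!\le5^{|\alpha|}\alpha!$. There are compactly supported cutoffs with finite norm, and all our cutoffs are of this kind.

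\begin{lemma}\label{lift}
Let $\mathcal C$ be a space of smooth functions stable under the $\partial_i$, and let $\Pi$ be a linear operator commuting with them. Suppose that $|\D v|_*\le B|h|_*$ whenever $v\in\mathcal C$ and $\Pi(c\cdot\D v-h)=0$. If $[c]_\rho\le1/(2B)$, then $\|\D v\|_{*,\rho}\le2B\|h\|_{*,\rho}$ for all such $v$ and $h$.
\end{lemma}
\textbf{Proof.} Apply the hypothesis to $\partial^\alpha v$, with $h$ replaced by
\[
\partial^\alpha h-\sum_{0\ne\beta\le\alpha}\tbinom\alpha\beta\,\partial^\beta c\cdot\D\partial^{\alpha-\beta}v .
\]
Sum over $|\alpha|\le j$ with the weights $\rho^\alpha/(\alpha!)^2$, absorb the terms containing $c$, and let $j\to\infty$. $\qquad\blacksquare$

\subsection{Parameters}\label{param}

The construction uses integers $q_n$, with $q_n\le q_{n+1}\le q_n+1$, and the numbers
\[
\Phi_{n+1}=\Phi_n^{q_n},\quad \delta_n=\Phi_n^{-2/3},\quad \Lambda_n=\Phi_n^{\varepsilon},\quad N_n=\Phi_{n+1}^{K_0},\quad M_n=q_n^4 .
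\]
Roughly, the $n$th wave has shear $\Phi_n$ and frequency $N_n$, and it makes $M_n$ crossings. At level $n$ we drop the index $n$, use a prime for $n+1$, and write $\ell=\delta_{n-1}$. Note that $N'=N^{q'}$.

The symbol $C_*$ denotes absolute constants. We first fix $\varepsilon>0$ so small that every power $\Lambda^{C_*}$ occurring below is at most $\Phi^{1/20}$. Two large absolute constants, $K_0$ and then $K$, are fixed in Section \ref{Sec_3}. Constants $C$ may depend on them, while $c_q,C_q>0$ may also depend on $q$.

Next we take $q_0$ so large that $\ell\ge\Lambda^{-1}$ and that every power $\Phi^C$ occurring below is at most $\Lambda'$. Finally, each statement at level $n$ is made under the assumption $\Phi\ge\Phi_*(q)$, for a sufficiently large threshold $\Phi_*(q)$. In particular $C_q\le\Lambda$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\Phi\to\infty$ with $q$ fixed.

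\section{Insertion of a short wave}\label{Sec_3}

In this section $Q$ is a quadrant with $\bar\eta=\eta_0+\delta$ and $\eta_0>0$. A function is called \textit{causal} if it vanishes for $\eta\le\eta_0$.

\subsection{The linearized equations}

A source $r=(r_1,r_2)$ is \textit{admissible} if it is causal, has zero mean on $\T^2$, and $r_2=0$ for $\xi\le0$.

\begin{lemma}\label{solver}
Let $F$ be a matrix field and $A\ge2$. Suppose that $|F|$, $|F^{-1}|$, $|F_\xi|$, $|F_\eta|$ are at most $A$, and that $[F]_\rho+[F_\xi]_\rho+[F_\eta]_\rho\le A^{-C_*}$. For each admissible $r$ there is a unique causal $v$ of zero mean with $\mathcal L_Fv=r$ and $\curl v=0$ for $\xi\le0$. It satisfies
\begin{equation}\label{solver_est}
\|\D v\|_{2,\rho}\le A^{C_*}e^{6A^4\delta}\big(\|\D\nabla\Delta^{-1}r_1\|_{2,\rho}+\|\nabla\Delta^{-1}r_2\|_{2,\rho}\big).
\end{equation}
If $F$ and $r$ are even in $a$, then $v$ is odd.
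\end{lemma}
\textbf{Proof.} After subtracting $\nabla\Delta^{-1}r_1$, we have to find $v=\nabla^\perp\psi$, causal and zero for $\xi\le0$, such that
\[
\curl\big(F^T(Fv_{\xi\eta}+F_\xi v_\eta+F_\eta v_\xi)-h\big)=0 .
\]
Here $h$ is causal and vanishes for $\xi\le0$, and $\|h\|_{2,\rho}$ is at most $A^{C_*}$ times the bracket in \eqref{solver_est}. Since $F^TF$ is positive definite, the equation expresses $\psi_{\xi\eta}$ through operators, bounded on every $H^j$, acting on $\psi_\xi$ and $\psi_\eta$. This Goursat problem has a unique smooth solution by Picard iteration. Uniqueness gives the parity.

Put $U_1=\|Fv_\xi\|_{L^2}$ and $U_2=\|Fv_\eta\|_{L^2}$. Testing with $v_\xi$, $v_\eta$ and $v_{\xi\eta}$ gives
\begin{gather*}
\partial_\eta U_1\le A^2U_2+A\|h\|_{L^2},\qquad \partial_\xi U_2\le A^2U_1+A\|h\|_{L^2},\\
\|Fv_{\xi\eta}\|_{L^2}\le A^2(U_1+U_2)+A\|h\|_{L^2}.
\end{gather*}
Let a star denote the supremum with the weight $e^{-6A^4(\eta-\eta_0)}$. Then
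\[
U_1^*\le(A^2U_2^*+Ah^*)/(6A^4),\qquad U_2^*\le3(A^2U_1^*+Ah^*),
\]
whence $(\D v)^*\le A^{C_*}h^*$. We conclude by Lemma \ref{lift}, applied with this weighted base norm and $\Pi=\curl$. $\qquad\blacksquare$

\subsection{Adding a wave to an exact solution}

In the next definition the derivations are $(\partial_\xi,\partial_\eta,\partial_\tau,\partial_\nu)$, and $F_-=\nabla\varphi_-$.

\begin{definition}\label{pair}
A \emph{pair of level $n$} consists of two solutions $\varphi_-,\varphi$ on $Q$ and a unit vector $\tau$ such that
\begin{align}
\sum_{i+j\le3}\|\partial_\xi^i\partial_\eta^jF_-\|_{\infty,\,\Phi^{-K}(1,1,1,1)}&\le\Lambda,\label{A1}\\
\|\varphi-\varphi_-\|_{\infty,\,\Phi^{-K}(1,1,1,1/N)}&\le\Phi^KN^{-1}.\label{A2}
\end{align}
\end{definition}

Thus $\varphi$ differs from $\varphi_-$ by a small displacement that oscillates rapidly only in the direction $\nu$. By (G2), $F$ and its derivatives in $(\xi,\eta)$ up to order three have norm at most $\Phi^C$ for half the radii of \eqref{A2}.

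\begin{proposition}[Insertion]\label{insertion}
Let $(\varphi_-,\varphi,\tau)$ be a pair of level $n$. Let $\tau'$ be a unit vector, and let $m',e',V'$ be the quantities \eqref{mVe} of $(\varphi,\tau')$. Let $W(\xi)\in(0,1]$ be nondecreasing, constant for $\xi\le0$, and such that
\begin{equation}\label{W}
|g|_W\le|g_{\xi\eta}-V'g|_W
\end{equation}
for all causal $g(\xi,\eta)$ vanishing for $\xi\le0$. Let $\zeta$ vanish on $(-\infty,0]$, with $\|\zeta\|_{\infty,c_q}\le C_q$, and let $|\lambda|\le\Phi'^{3/2}W(0)$. Let $g'$ be the causal solution of
\[
g'_{\xi\eta}=V'g',\qquad g'=\lambda\,m'\,\zeta\big((\eta-\eta_0)/\delta\big)\quad\text{for }\xi\le0 .
\]
Then there is a solution $\varphi'$ on $Q$ such that:
\begin{itemize}
\item[\rm (1)] $\varphi'-\varphi$ is causal and $(\varphi,\varphi',\tau')$ is a pair of level $n+1$;
\item[\rm (2)] at $a=0$ we have $F'=F+g'\,e'\otimes\nu'+E'$, with $\|E'\|_{C^2(Q)}\le\Phi'^{-2}$;
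\item[\rm (3)] the derivatives of $\varphi'-\varphi$ of order $j\le\sqrt q$ are at most $N'^{2j}W(\xi)+N'^{-1/2}$.
\end{itemize}
\end{proposition}
\textbf{Proof.} We look first for an approximate solution
\begin{equation}\label{ansatz}
\varphi+\bar Y(\xi,\eta,a)+N'^{-1}w(\xi,\eta,a,\theta),\qquad\theta=N'\nu'\cdot a .
\end{equation}
Both unknowns are causal and odd in $(a,\theta)$. The profile $w$ is $2\pi$-periodic with zero mean in $\theta$, and is supported in a box
\[
\mathcal U=\{|a\cdot\tau|\le\Phi^{-C},\ |a\cdot\nu|\le\Phi^{-C}/N\}.
\]
By \eqref{A1}, \eqref{A2} and $\det F=1$, we can choose $\mathcal U$ so that the potential computed at any $a\in\mathcal U$ differs from $V'$ by at most $\frac12$.

We use the derivations $(\partial_\xi,\partial_\eta,\partial_\tau,\partial_\nu,\partial_\theta)$ and the radii $\rho=\Phi^{-C}(1,1,1,1/N,1)$, with $C$ large enough for the finitely many smallness conditions below. Put
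\[
k=\lceil\Phi'^9\rceil,\qquad\rho^{(i)}=\Big(1-\frac{i}{4k}\Big)\rho,\quad 0\le i\le k+2 .
\]
In Steps 1 and 2, an estimate without indicated radii holds with $\rho^{(i+1)}$ on the left and $\rho^{(i)}$ on the right. By subdividing this gap, a bounded number of such estimates can be composed. By (G2), each of $\partial_\xi,\partial_\eta,\partial_\tau,\partial_\theta$ costs a factor $\Phi'^{C_*}$. A derivative $\partial_\nu$, or the Sobolev embedding, costs $N^{C_*}$.

\medskip\noindent\textit{Step 1: two linear solvers.} Lemma \ref{solver} applies to $F_-$ with $A=\Lambda$, by \eqref{A1} and (G3), and $6\Lambda^4\delta\le1$. Put $\mathcal S_0r=F_-v$, where $\mathcal L_{F_-}v=r$. Then $\B(\varphi_-,\mathcal S_0r)=r$ by \eqref{lin}, and
\begin{equation}\label{S0}
\|\mathcal S_0r\|_2\le\Phi'^{C_*}\|\nabla\Delta^{-1}r\|_2,\qquad\|\nabla\mathcal S_0r\|_2\le\Phi'^{C_*}\|r\|_2 .
\end{equation}
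For the second bound, apply \eqref{solver_est} to $\partial_av$. The commutator has the form $(0,\curl(\partial_ac\cdot\D v))$, where $c$ is quadratic in $F_-$ and its first derivatives in $(\xi,\eta)$. By \eqref{A1}, $\partial_ac$ has norm at most $\Phi^C$.

On functions of $(a,\theta)$, the substitution in \eqref{ansatz} turns $\B$ into $\B^\sharp=\B+N'\B^\theta$. Here $\B$ acts in $a$ only, and $\B^\theta$ is defined like $\B$, with the bracket $\partial_{\tau'}X\,Z_\theta-X_\theta\,\partial_{\tau'}Z$. Since $F^TF_{\xi\eta}$ is symmetric, for $w_\theta=Fv$ we have
\[
\B^\theta(\varphi,w)=\big(v\cdot\nu',\ F\tau'\cdot(Fv_{\xi\eta}+F_\xi v_\eta+F_\eta v_\xi)\big).
\]
For $v=\phi\,\tau'$ the second component equals
\[
\mathcal T\phi:=|F\tau'|\,\Big((|F\tau'|\phi)_{\xi\eta}-|F\tau'|_{\xi\eta}\,\phi\Big).
\]
Its coefficients are quadratic in $F,F_\xi,F_\eta$.

By the choice of $\mathcal U$, \eqref{W} holds with constant $2$ at every $a\in\mathcal U$. The equation then bounds the mixed derivative. Integrating it bounds the first derivatives, because $W$ is nondecreasing. Hence $|\D\phi|_W\le\Phi^C|\mathcal T\phi|_W$ for causal $\phi$ that are supported in $\mathcal U$ and vanish for $\xi\le0$. Lemma \ref{lift} and (G3) give
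\begin{equation}\label{T}
\|\D\phi\|_{W,\rho^{(i)}}\le\Phi^C\|\mathcal T\phi\|_{W,\rho^{(i)}} .
\end{equation}

Now let $r$ be causal, supported in $\mathcal U$ and of zero mean in $\theta$, with $r_2=0$ for $\xi\le0$. We solve $\B^\theta(\varphi,w)=r$ by taking $v=r_1\nu'+\phi\,\tau'$ and solving the scalar Goursat problem for $\phi$ with zero data. This defines $w=\mathcal S_1r$, and
\begin{equation}\label{S1}
\|\mathcal S_1r\|_W\le\Phi'^{C_*}\|r\|_W .
\end{equation}

Let $\chi(a)$ be an even cutoff adapted to $\mathcal U$, with $\chi(0)=1$. Let $\phi_0$ be the causal solution of $\mathcal T\phi_0=0$ that equals $\lambda\chi(a)\zeta((\eta-\eta_0)/\delta)$ for $\xi\le0$, and put $w_0=\phi_0F\tau'\sin\theta$. Then $\B^\theta(\varphi,w_0)=0$, and $m'\phi_0=g'$ at $a=0$. Applying \eqref{T} to the difference between $\phi_0$ and its data, we get
\begin{equation}\label{w0}
\|w_0\|_{W,\rho}\le\Phi^C\Phi'^{3/2}.
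\end{equation}

\medskip\noindent\textit{Step 2: a finite iteration.} Let $Y_p=\varphi-\varphi_-$, and let $\langle\cdot\rangle$ be the mean in $\theta$. The expression \eqref{ansatz} is a solution if $(\bar Y,w)$ is a fixed point of the map $\Psi(\bar Y,w)=(\bar Y^+,w^+)$ defined by
\begin{align*}
\bar Y^+&=-\mathcal S_0\Big[\B(Y_p,\bar Y)+\tfrac12\B(\bar Y,\bar Y)+\tfrac12N'^{-2}\langle\B^\sharp(w,w)\rangle\Big],\\
w^+&=w_0-\mathcal S_1\Big[N'^{-1}\B(\varphi,w)+N'^{-1}\B^\sharp(\bar Y,w)\\
&\hspace{7em}+\tfrac12N'^{-2}\big(\B^\sharp(w,w)-\langle\B^\sharp(w,w)\rangle\big)\Big].
\end{align*}
Brackets have zero integral, so the first source is admissible. The map $\Psi$ preserves causality, parity and support.

The only term with no factor $1/N'$ that is linear in the unknowns is $\B(Y_p,\bar Y)$. It is a sum of brackets $\{X,Z\}$, where $X$ is a component of $Y_p$ or $Y_{p,\xi\eta}$ and $Z$ is a component of $\bar Y$ or $\bar Y_{\xi\eta}$. By \eqref{A2}, $X$ and $\partial_\tau X$ have norm at most $\Phi^C/N$, and $\partial_\nu X$ has norm at most $\Phi^C$. We write the bracket in two ways,
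\[
\{X,Z\}=\curl(X\nabla Z)=\partial_\tau X\,\partial_\nu Z-\partial_\nu X\,\partial_\tau Z,
\]
and use one for each bound in \eqref{S0}. This gives
\begin{align*}
\|\mathcal S_0\B(Y_p,\bar Y)\|_2&\le\Phi'^{C_*}N^{-1}\|\nabla\bar Y\|_2,\\
\|\nabla\mathcal S_0\B(Y_p,\bar Y)\|_2&\le\Phi'^{C_*}\big(N^{-1}\|\nabla\bar Y\|_2+\|\bar Y\|_2\big).
\end{align*}
Accordingly we introduce the norms
\[
\mathcal N_i(\bar Y,w)=N'^{1/2}\big(\|\nabla\bar Y\|_{2,\rho^{(i)}}+N^{1/2}\|\bar Y\|_{2,\rho^{(i)}}\big)+\|w\|_{W,\rho^{(i)}} .
\]
On the ball $\mathcal N_i\le\Phi'^2$, every other term of $\Psi$ has Lipschitz constant at most $N^{C_*}N'^{-1/2}$ from $\mathcal N_i$ to $\mathcal N_{i+1}$. Indeed, each is linear or bilinear, and carries either a factor $1/N'$ or a factor $\bar Y$, whose norm is at most $N'^{-1/2}\mathcal N_i$. The weight is respected because $W\le1$ and every term in the source of $w^+$ contains $w$.

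The Lipschitz constant of $\Psi$ is therefore at most
\[
\Phi'^{C_*}N^{-1/2}+N^{C_*}N'^{-1/2}.
\]
We fix $K_0$ so that the first term is at most $\frac18$. The second is at most $\frac18$ because $N'=N^{q'}$.

Start from $(0,w_0)$. The first increment has $\mathcal N_1\le N^{C_*}N'^{-1/2}$. By \eqref{w0} the iterates stay in the ball, and each increment is at most a quarter of the previous one in the next norm. Let $(\bar Y,w)$ be the $k$th iterate. Then
\begin{equation}\label{iter}
\|\bar Y\|_{\infty,\rho/2}\le N^{C_*}/N',\qquad\|w-w_0\|_{W,\rho/2}\le N^{C_*}N'^{-1/2}.
\end{equation}
The residual of \eqref{ansatz} is $\B(\varphi_-,\bar Y-\bar Y^+)+\B^\theta(\varphi,w-w^+)$, and its norm is at most $4^{-k}N^{C_*}$.

\medskip\noindent\textit{Step 3: the exact solution.} Let $\varphi^0$ be the map \eqref{ansatz}. It is well defined on $\T^2$ because $w$ is supported in $\mathcal U$. We now use the derivations $(\partial_\xi,\partial_\eta,\partial_{\tau'},\partial_{\nu'})$. By (G4), for the radii $N^{-2}(1,1,1,1/N')$ we have
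\begin{equation}\label{app}
\|\varphi^0-\varphi\|_\infty\le N^{C_*}/N',\qquad\|\mathcal F(\varphi^0)\|_\infty\le e^{-k}.
\end{equation}
Moreover, \eqref{w0} and \eqref{iter} show that $|F^0|$, $|F^0_\xi|$, $|F^0_\eta|$ and $|(F^0)^{-1}|$ are at most $\frac12\Phi'^2$.

We fix $K$ to be a large multiple of $K_0$ and put $\varrho=\Phi'^{-K}(1,1,1,1/N')$. By (G3), $F^0$ satisfies the hypotheses of Lemma \ref{solver} with $A=\Phi'^2$ and radii $2\varrho$, with a factor two to spare. Define Newton iterates, as in \cite{Mo1961}, by
\[
\varphi^{i+1}=\varphi^i+F^iv^i,\qquad\mathcal L_{F^i}v^i=-\mathcal F(\varphi^i).
\]
The sources are admissible and even. By \eqref{lin},
\[
\mathcal F(\varphi^{i+1})=\big(\dv(\mathcal F_l(\varphi^i)v^i)\big)_{l=1,2}+\tfrac12\B(F^iv^i,F^iv^i).
\]
Let $\epsilon_i$ be the norm of $\mathcal F(\varphi^i)$ for the radii $(1+2^{-i})\varrho$, and let $L=\exp(C_*\Phi'^8)$. Note that $L$ exceeds every fixed power of $N'$. By Lemma \ref{solver} and (G2),
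\[
\epsilon_{i+1}\le L\,2^{C_*i}\epsilon_i^2,
\]
and both $F^iv^i$ and its derivatives of order at most two have norm at most $L\,2^{C_*i}\epsilon_i$ for the next radii.

Since $\epsilon_0\le\exp(-\Phi'^9)$, the hypotheses of Lemma \ref{solver} persist and the iterates converge to a solution $\varphi'$, with
\begin{equation}\label{corr}
\|\varphi'-\varphi^0\|_{\infty,\varrho}\le\exp(-\Phi'^9/2).
\end{equation}

It remains to read off the conclusions. Property \eqref{A2} at level $n+1$ follows from \eqref{app} and \eqref{corr}. Property \eqref{A1} at level $n+1$ follows from the observation after Definition \ref{pair}, from (G4), and from $\Phi^C\le\Lambda'$.

At $a=0$ we have $\theta=0$ and $w_{0,\theta}=g'e'$. By \eqref{iter} and \eqref{corr}, all other contributions to $F'-F$ are at most $N^{C_*}N'^{-1/2}$ in $C^2(Q)$. This is (2).

Finally, a derivative of order $j\le\sqrt q$ of the last term in \eqref{ansatz} is at most
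\[
C_q\Phi'^2N'^{-1}(N^2N')^jW\le N'^{2j}W,
\]
and such a derivative of $\bar Y$ is at most $C_qN^{C_*+2j}/N'\le\frac12N'^{-1/2}$. Together with \eqref{corr}, this is (3). $\qquad\blacksquare$

\begin{remark}{\rm
The map $\Psi$ loses derivatives, and we do not claim that it has a fixed point. Stopping after many steps, with an exponentially small error, is the device of \cite{Ne1984}. That error is small enough to survive every instability of the shears, including those of Kelvin-Helmholtz type, since their effect is bounded by the exponential in \eqref{solver_est}.}
\end{remark}

\section{Amplification by spacelike crossings}\label{Sec_4}

Throughout this section, matrices and amplitudes are evaluated at $a=0$.

\subsection{Amplifying configurations}

For an integer $M$, put $\omega=(M+\frac14)\pi$. Let $\beta$ be a Gevrey function with values in $[0,1]$, equal to $0$ for $x\le0$ and to $1$ for $x\ge1/(100M)$. Define
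\[
h_M(x)=1+\beta(x)(\cos\omega x-1).
\]
The \textit{windows} are the intervals
\[
J_i=\{x\mid|\omega x-(i-\tfrac12)\pi|\le\pi/8\}\subset(0,1),\qquad 1\le i\le M .
\]

\begin{definition}\label{config}
A \emph{configuration of level $n$} is a pair $(\varphi_-,\varphi,\tau)$ of level $n$ on the quadrant with vertex $(\xi_0+\ell,\eta_0+\delta)$, where $\xi_0,\eta_0>0$, together with a solution $g$ of $g_{\xi\eta}=Vg$, satisfying {\rm (B1)--(B3)} below. Here $m,e,V$ belong to $(\varphi_-,\tau)$, and $m_*,V_*$ are their values at $(\xi_0,\eta_0)$. We put $G=g+\Phi m$ and $R=[\xi_0,\xi_0+\ell]\times[\eta_0,\eta_0+\delta]$.
\begin{itemize}
\item[\rm (B1)] For $\xi\le\xi_0$ we have $\varphi=\varphi_-$ and $g=0$. Moreover $F=F_-+g\,e\otimes\nu+E$, with $\|E\|_{C^2}\le\Phi^{-2}$.
\item[\rm (B2)] We have $|V_*+1|\le\frac12-\ell^{1/4}$ and, on $R$,
\[
|V-V_*|\le\ell^{1/2},\qquad|m/m_*-1|\le\ell^{1/2},\qquad|m_\eta(\xi_0,\eta)|\le\ell^2m_* .
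\]
\item[\rm (B3)] The function $\mathsf h(x)=G(\xi_0+\ell x,\eta_0)/(\Phi m_*)$ satisfies
\[
\|\mathsf h-h_M\|_{C^1[0,1]}\le(1000M)^{-1}.
\]
\end{itemize}
\end{definition}

Put $\mathsf H(x)=\int_0^x\mathsf h$, which is close to $\omega^{-1}\sin\omega x$. By (B3), $|\mathsf h|\ge\frac13$ off the windows. In each $J_i$ the function $\mathsf h$ has exactly one zero $x_i$, and
\begin{equation}\label{signs}
1\le|\mathsf h'|\le C_q,\qquad c_q\le|\mathsf H|\le2,\qquad\mathsf h'\,\mathsf H<0\qquad\text{on }J_i .
\end{equation}
Since $V_*<0$, the last inequality will make all the crossings of the level $G=0$ spacelike.

We fix such a configuration, and choose as the next direction
\[
\tau'=(\nu+\Phi\tau)/\sqrt{1+\Phi^2}.
\]
We use the coordinates $\xi=\xi_0+\ell x$ and $\eta=\eta_0+\delta y$, with $x^0:=-\xi_0/\ell\le x\le1$ and $0\le y\le1$. We also put
\[
\Theta=\Phi m_*^2,\qquad\mu=\Theta\,\ell\,\delta\,|V_*| .
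\]
By \eqref{A1} we have $\Lambda^{-1}\le m\le\Lambda$. Hence $\Phi^{1/4}\le\mu\le\Phi^{2/5}$, and in particular
\begin{equation}\label{small}
\mu\,\delta\,\Lambda^{C_*}=o(1).
\end{equation}

\begin{lemma}\label{potential}
The potential $V'$ of $(\varphi,\tau')$ decomposes as $\ell\delta V'=\mathcal V+\mathcal E$, where $\sup_y\int|\mathcal E|\,dx\le\Lambda^{C_*}\delta$ and $\mathcal V$ vanishes off the windows. On each window,
\begin{equation}\label{calV}
\mathcal V=(1+o(1))\frac{f_xf_y}{(1+f^2)^2},
\end{equation}
for a function $f$ satisfying
\begin{equation}\label{f}
f=\pm\Theta(\mathsf h+o(1)),\quad f_x=\Theta(|\mathsf h'|+o(1)),\quad f_y=\mu(|\mathsf H|+o(1)).
\end{equation}
For $x\in[0,1]$ off the windows, the function $\hat m=\sqrt{1+\Phi^2}\,m'$ and the potential satisfy
\begin{equation}\label{off}
\hat m=\Phi m_*(|\mathsf h|+o(1)),\qquad|\hat m_\eta|\le\hat m,\qquad|V'-V|\le\Lambda^{C_*}/\Phi .
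\end{equation}
\end{lemma}
\textbf{Proof.} The function $G$ solves $G_{\xi\eta}=VG$, and equals $\Phi m$ for $\xi\le\xi_0$. Integrating this equation on $R$ and using (B2), we get
\begin{equation}\label{G}
\begin{gathered}
G=\Phi m_*(\mathsf h+o(1)),\qquad G_x=\Phi m_*(\mathsf h'+o(1)),\\
G_y=\Phi m_*\ell\delta\,(V_*\mathsf H+o(1)).
\end{gathered}
\end{equation}
The bound on $m_\eta(\xi_0,\cdot)$ in (B2) is what makes the boundary term in $G_y$ negligible.

Since $\det F_-=1$, (B1) gives
\[
F(\nu+\Phi\tau)=Pe+Se^\perp,\qquad P=G+P_0,\qquad S=m^{-1}+O(\Phi^{-1}),
\]
where $P_0$ and $S$ have $C^2$ norms at most $\Lambda^{C_*}$. Thus $\hat m^2=P^2+S^2$, and differentiating twice yields
\begin{equation}\label{Vprime}
V'=\frac{PP_{\xi\eta}+SS_{\xi\eta}}{\hat m^2}+\frac{(SP_\xi-PS_\xi)(SP_\eta-PS_\eta)}{\hat m^4}.
\end{equation}
We have $P_{\xi\eta}=VP+O(\Lambda^{C_*})$, so the first fraction is $V+O(\Lambda^{C_*}/\hat m)$. As $\hat m\ge S\ge1/(2\Lambda)$, it is bounded by $\Lambda^{C_*}$.

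Off the windows, including where $x\le0$, we have $|P|\ge\Phi\Lambda^{-C_*}$ and $|P_\xi|+|P_\eta|\le\Lambda^{C_*}|P|$. The second fraction is then at most $\Lambda^{C_*}\Phi^{-2}$. Together with \eqref{G}, this gives \eqref{off}.

On a window, put $\mathcal V=S^2P_xP_y/\hat m^4$ and $f=\pm m_*P$, with the sign of $\mathsf h'$. Then \eqref{f} follows from \eqref{G}, \eqref{signs} and $V_*<0$, and \eqref{calV} follows from $m_*S=1+o(1)$.

The remaining terms of \eqref{Vprime} contain a derivative of $S$. On the window, $|S_y|\le\Lambda^{C_*}\delta$, $|S_x|\le\Lambda^{C_*}$ and $|P_y|\le C_q\delta|P_x|$. Hence these terms contribute to $\ell\delta V'$ at most
\[
\Lambda^{C_*}\delta\Big(1+\frac{|f|\,f_x}{(1+f^2)^2}\Big),
\]
whose integral in $x$ is at most $\Lambda^{C_*}\delta$. $\qquad\blacksquare$

\subsection{Passage through the crossings}

For a window $J=J_i$, define
\[
\mathcal Kg(x,y)=\int_0^y\int_{J\cap(-\infty,x]}\mathcal V\,g\;dx'dy'.
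\]

\begin{lemma}\label{crossing}
Let $g=g_0+\mathcal Kg$ on $J\times[0,1]$, with $g_0$ continuous.
\begin{itemize}
\item[\rm (1)] $\int_J\mathcal V|g|\,dx\le C_q\,\mu\sup|g_0|$ for every $y$.
\item[\rm (2)] If $g_0=\gamma(y)+o(1)$, where $\gamma(0)=0$ and $|\gamma'|\le C_q$, then
\[
\int_J\mathcal Vg\,dx=\mu\big(\pi|\mathsf H(x_i)|\,\gamma(y)+o(1)\big).
\]
\end{itemize}
\end{lemma}
\textbf{Proof.} The function $f$ increases in both variables. We use $\sigma'=f(x',y')$ in place of $x'$ as a variable of integration. If $f(x,y)=\sigma$, then the set of $y'\le y$ with $f(x,y')\ge\sigma'$ has length at most $C_q(\sigma-\sigma')/\mu$. Hence $\mathsf M(\sigma)=\sup_{f\le\sigma}|g|$, taken to be zero if this set is empty, satisfies
\[
\mathsf M(\sigma)\le\sup_{f\le\sigma}|g_0|+C_q\int_{-\infty}^\sigma\frac{(\sigma-\sigma')\,\mathsf M(\sigma')}{(1+\sigma'^2)^2}\,d\sigma'.
\]
Now $\sigma-\sigma'\le(1+\sigma_+)(1+|\sigma'|)$. Gronwall's lemma, applied to $\mathsf M(\sigma)/(1+\sigma_+)$, gives
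\begin{equation}\label{gronwall}
\mathsf M(\sigma)\le C_q(1+\sigma_+)\sup_{f\le\sigma}|g_0| .
\end{equation}
Since $(1+\sigma_+)(1+\sigma^2)^{-2}$ is integrable, this proves (1).

For (2), consider $\Gamma(\sigma)=\sqrt{1+\sigma^2}\,(\frac\pi2+\arctan\sigma)$. It solves $\Gamma''=\Gamma/(1+\sigma^2)^2$, with $\Gamma(-\infty)=1$, $\Gamma'(-\infty)=0$ and $\Gamma'(+\infty)=\pi$. Therefore
\[
\Gamma(\sigma)=1+\int_{-\infty}^\sigma\frac{(\sigma-\sigma')\Gamma(\sigma')}{(1+\sigma'^2)^2}\,d\sigma',\qquad\int_\R\frac{\Gamma(\sigma)}{(1+\sigma^2)^2}\,d\sigma=\pi .
\]
Put $\tilde g=\gamma(y)\Gamma(f)$. We claim that $\tilde g-\gamma-\mathcal K\tilde g=o(1)$ on $\{f\le\sigma_0\}$, for each fixed $\sigma_0>0$.

Fix a large $\sigma_1$. In $\mathcal K\tilde g$, and in the integral for $\Gamma$, the part $\sigma'\le-\sigma_1$ is at most $C_q(1+\sigma_0)\sigma_1^{-2}$. On the remaining part we have $y-y'\le C_q(\sigma_0+\sigma_1)/\mu$ and, by \eqref{f}, $x,x'=x_i+o(1)$. Hence
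\[
\gamma(y')=\gamma(y)+o(1),\qquad f_y=\mu|\mathsf H(x_i)|(1+o(1)).
\]
For given $\sigma'$, the integral of $f_y\,dy'$ is then $(\sigma-\sigma')(1+o(1))$, unless the range of $y'$ is cut by the condition $y'\ge0$. In that case $y=o(1)$, so $\gamma(y)=o(1)$ and both contributions are $o(1)$. Letting $\Phi\to\infty$ and then $\sigma_1\to\infty$ proves the claim.

By \eqref{gronwall}, applied to $g-\tilde g$, we get $g=\tilde g+o(1)$ on $\{f\le\sigma_0\}$. We insert this in $\int_J\mathcal Vg\,dx$, and control the part $|f|\ge\sigma_0$ by \eqref{gronwall}. Letting $\sigma_0\to\infty$ gives (2). $\qquad\blacksquare$

\medskip

Choose points $x^0<x^1<\dots<x^M=1$ such that $J_i\subset(x^{i-1},x^i)$. Put $W=\mu^{i-M}$ on $(x^{i-1},x^i]$, and $W=\mu^{1-M}$ for $x\le x^0$. Let $\mathcal I\gamma(y)=\int_0^y\gamma$.

\begin{proposition}[Amplification]\label{amplification}
The weight $W$ satisfies \eqref{W}. Moreover, let $\tilde g$ be a causal solution of $\tilde g_{\xi\eta}=V'\tilde g$ such that $\tilde g(x^0,\cdot)=\zeta+o(1)$ in $C^1[0,1]$, where $\zeta(0)=0$ and $|\zeta'|\le C_q$. Then, for $x$ to the right of $J_M$,
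\begin{equation}\label{ampl}
\tilde g(x,\cdot)=c\,\mu^M\big(\mathcal I^M\zeta+o(1)\big)\quad\text{in }C^1[0,1],\qquad c=\prod_{i=1}^M\pi|\mathsf H(x_i)| .
\end{equation}
\end{proposition}
\textbf{Proof.} Let $g$ be a causal solution of $g_{\xi\eta}-V'g=r$, and let $\|g\|_i$ be its supremum over $[x^{i-1},x^i]\times[0,1]$. On this rectangle $g=g_0+\mathcal Kg$, where
\[
g_0=g(x^{i-1},y)+\iint(\ell\delta\,r+\mathcal Eg).
\]
By Lemma \ref{crossing}(1), $\|g\|_i\le C_q\mu\|g_0\|_i$. By \eqref{small}, the term containing $\mathcal E$ can be absorbed, so that
\[
\|g\|_i\le C_q\,\mu\,\Big(\sup|g(x^{i-1},\cdot)|+\delta\,\mu^{i-M}|r|_W\Big).
\]
If $g(x^0,\cdot)=0$, induction on $i$ gives $|g|_W\le C_q\mu\delta|r|_W\le|r|_W$. This is \eqref{W}.

Now let $r=0$ and $g=\tilde g$. Suppose that
\[
g(x^{i-1},\cdot)=c_{i-1}\mu^{i-1}(\mathcal I^{i-1}\zeta+o(1))\quad\text{in }C^1,
\]
where $c_{i-1}$ is the partial product in \eqref{ampl}. Then $\|g\|_i\le C_q\mu^i$, so $\int|\mathcal Eg|\,dx=o(1)\mu^{i-1}$ by \eqref{small}. For $x\le x^i$ to the right of $J_i$, Lemma \ref{crossing}(2) gives
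\[
g_y(x,y)=g_y(x^{i-1},y)+\int_{x^{i-1}}^x(\mathcal V+\mathcal E)g\,dx'=c_i\mu^i\big(\mathcal I^{i-1}\zeta+o(1)\big).
\]
Since $g(x,0)=0$, the induction continues. $\qquad\blacksquare$

\subsection{The next configuration}

\begin{proposition}[Reproduction]\label{step}
Given a configuration of level $n$, there is a solution $\varphi'$ on $Q$ with the following properties.
\begin{itemize}
\item[\rm (1)] $\varphi'=\varphi$ for $\eta\le\eta_0$. On $(Q\setminus R)\times\T^2$, the derivatives of $\varphi'-\varphi$ of order at most $\sqrt q$ are bounded by $2N'^{-1/2}$.
\item[\rm (2)] After restriction to a smaller quadrant and exchange of $\xi$ and $\eta$, the triple $(\varphi,\varphi',\tau')$ is part of a configuration of level $n+1$. In the original coordinates its rectangle is
\[
R'=[\xi_*,\xi_*+\delta']\times[\eta_0,\eta_0+\delta]\subset R,\qquad\xi_*\ge\xi_0+\ell/2 .
\]
\end{itemize}
\end{proposition}
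\textbf{Proof.} Consider the interval $|\omega x-M\pi|\le\pi/4$. It ends at $x=1$ and lies to the right of $J_M$. The function $|h_M|$ equals $1$ at its midpoint and $1/\sqrt2$ at its ends. By \eqref{off} and (B3), $m'(\cdot,\eta_0)$ attains its maximum over this interval at a point $x_*$ whose distance from the ends is at least $c_q$. Put $\xi_*=\xi_0+\ell x_*$ and $m'_*=m'(\xi_*,\eta_0)$. Then $R'\subset R$ and
\begin{equation}\label{crest}
m'_\xi(\xi_*,\eta_0)=0 .
\end{equation}

We apply Proposition \ref{insertion} with the weight of Proposition \ref{amplification} and with
\[
\zeta=\frac{d^M}{dy^M}h_{M'},\qquad\lambda=\frac{\Phi'\,m'_*}{c\,\mu^M\,m'(0,\eta_0)} .
\]
This is allowed, since $|\lambda|\le\Phi^C\Phi'\,W(0)$.

For $\xi\le\xi_0$ we have $W=\mu^{1-M}\le\Phi^{-(q^4-1)/4}$, while $N'=\Phi^{K_0qq'}$. Hence $W\le N'^{-2\sqrt q-1}$ there, and (1) follows from Proposition \ref{insertion}(3).

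We turn to (2), where $\delta$ now plays the role of $\ell$. Property (B1) is contained in Proposition \ref{insertion}.

On $R'$ we have $|V'-V|\le\Lambda^{C_*}/\Phi$ by \eqref{off}, and $V$ has Lipschitz constant at most $\Lambda^{C_*}$ by \eqref{A1}. Thus the oscillation of $V'$ on $R'$ is at most $\delta^{1/2}$. Also $|V'_*-V_*|\le2\ell^{1/2}$, which gives $|V'_*+1|\le\frac12-\delta^{1/4}$.

Next, $|m'_\eta|\le m'$ on $R'$ by \eqref{off}, and $|m'_\xi|+|m'_{\xi\xi}|\le\Phi^Cm'_*$. Since $\Phi^C\delta'\le\delta^2$, we obtain $|m'/m'_*-1|\le\delta^{1/2}$ on $R'$. By \eqref{crest} we also get $|m'_\xi(\xi,\eta_0)|\le\delta^2m'_*$. This proves (B2).

Finally, at $\xi=0$ we have $m'=|F_-\tau'|$, so $m'(0,\eta)/m'(0,\eta_0)=1+o(1)$ in $C^1$ as a function of $y$. Since $\mathcal I^M\zeta=h_{M'}-1$, \eqref{ampl} gives
\[
g'(\xi_*,\eta_0+\delta y)=\Phi'm'_*\big(h_{M'}(y)-1+o(1)\big)\quad\text{in }C^1[0,1].
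\]
Moreover $m'(\xi_*,\eta_0+\delta y)/m'_*=1+o(1)$ in $C^1[0,1]$. Adding $\Phi'm'$ to $g'$ yields (B3). $\qquad\blacksquare$

\section{The singular solution}\label{Sec_5}

We now prove Theorem \ref{main}.

\paragraph{Choice of the parameters.} Take $q_0$ as in \S\ref{param} and $\Phi_0\ge\Phi_*(q_0)$. Put $q_{n+1}=q_n+1$ if $\Phi_{n+1}\ge\Phi_*(q_n+1)$, and $q_{n+1}=q_n$ otherwise. Then $\Phi_n\ge\Phi_*(q_n)$ for all $n$. Since $\Phi_n\to\infty$, we also have $q_n\to\infty$.

\paragraph{The first configuration.} Let $\beta_0$ be a Gevrey function with $\beta_0(\xi)=0$ for $\xi\le0$ and $\beta_0(\xi)=\xi$ for $\xi\ge1$. The shear
\[
\varphi_0(\xi,\eta,a)=(a_1+\vartheta\sin a_2,\ a_2),\qquad\vartheta=\beta_0(\xi)-\beta_0(\eta),
\]
is a solution, because $\varphi_{0,\xi\eta}=0$. For $\tau'=(0,1)$ we find, near $(\xi,\eta)=(2,2)$,
\[
m'=\sqrt{1+(\xi-\eta)^2},\qquad V'=-\big(1+(\xi-\eta)^2\big)^{-2}.
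\]
The triple $(\varphi_0,\varphi_0,\tau')$ is a pair of level $0$ on the quadrant with vertex $(3,2+\delta_0)$. We take $\eta_0=2$. As $V'$ is bounded and $\delta_0$ is small, \eqref{W} holds with $W=1$.

Apply Proposition \ref{insertion} with $\zeta=h_{M_1}-1$ and $\lambda=\Phi_1/\sqrt5$. Since $m'(0,2)=\sqrt5$, we get
\[
g'(2,2+\delta_0y)=\Phi_1(\zeta(y)+o(1))\quad\text{in }C^1[0,1].
\]
After exchanging $\xi$ and $\eta$, this is a configuration of level $1$, whose rectangle is $[2,2+\delta_1]\times[2,2+\delta_0]$ in the original coordinates. Indeed, (B2) is clear from the formulas for $m'$ and $V'$.

\paragraph{Passage to the limit.} Proposition \ref{step} now provides solutions $\varphi_n$ on decreasing quadrants $Q_n$. It also provides nested rectangles $R_n$, each having the same upper right corner as $Q_n$. The rectangles shrink to a point $P_\infty=(\xi_\infty,\eta_\infty)$, which is the vertex of $Q_\infty=\bigcap Q_n$.

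A compact subset of $Q_\infty\setminus\{P_\infty\}$ meets only finitely many $R_n$. By Proposition \ref{step}(1) and $q_n\to\infty$, the $\varphi_n$ converge with all their derivatives on such sets. The limit $\varphi$ is a smooth solution on $Q_\infty\setminus\{P_\infty\}$. By \eqref{A2}, $\varphi_\xi$ and $\varphi_\eta$ are bounded, since $\sum\Phi_n^{2K}/N_n<\infty$.

Let $\Xi$ be a smooth nondecreasing function such that $\Xi(\xi)=\xi$ for $\xi\le0$, $\Xi=\xi_\infty$ for $\xi\ge T/2$, and
\[
\Xi(\xi)=\xi_\infty-\exp\big(-1/(T/2-\xi)\big)\quad\text{just to the left of }T/2 .
\]
Define $\mathrm H(\eta)$ in the same way, with $\eta_\infty$. Then $\varphi(\Xi(\xi),\mathrm H(\eta),\cdot)$ solves $\mathcal F=0$ and is smooth outside the set $\{\xi\ge T/2,\ \eta\ge T/2\}$. This set meets $\{t\le T\}$ only at $(t,s)=(T,0)$.

The associated fields $z^\pm$ solve \eqref{Elsasser} and are bounded. Moreover $z^+$ vanishes unless $0\le\xi\le T/2$, and $z^-$ vanishes unless $0\le\eta\le T/2$. This proves part (1) of the theorem.

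\paragraph{Divergence of the vorticity and the current.} Consider the levels $n$ at which the coordinates have the orientation of Definition \ref{config}, that is, every second level. Let $P_n=(\xi_0+\ell x_1,\eta_0)$, where $x_1$ is the first zero of $\mathsf h$. Then $P_n\in Q_\infty$, $P_n\to P_\infty$, and $P_n\notin R_j$ for $j>n$.

By Proposition \ref{step}(1), the derivatives of $\varphi-\varphi_n$ of order at most two are $O(N_{n+1}^{-1/2})$ at $P_n$. By (B1), at $P_n$ and $a=0$, the matrix $F$ of the limit $\varphi$ therefore agrees with
\[
F_-\big(I+(g/m)\,\tau\otimes\nu\big)
\]
up to $O(\Phi^{-2})$, together with its first derivatives in $(\xi,\eta)$. Since $G=0$ at $P_n$, we have $m^2\,d(g/m)=m\,dG$ there. It follows that
\[
F_\xi F^{-1}=mG_\xi\,e\otimes e^\perp+O(\Lambda^{C_*}),\qquad F_\eta F^{-1}=mG_\eta\,e\otimes e^\perp+O(\Lambda^{C_*}).
\]
By \eqref{signs} and \eqref{G},
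\[
|mG_\xi|\ge\Theta/(2\ell),\qquad|mG_\eta|\le C_*\Theta\ell,\qquad\text{where }\Theta\ge\Phi\Lambda^{-2}.
\]

Let $(t_n,s_n)$ be the point corresponding to $P_n$ under the reparametrization. Then $t_n<T$ and $(t_n,s_n)\to(T,0)$. At this point and at the origin of $\T^2$,
\[
\nabla z^+=\Xi'F_\xi F^{-1},\qquad\nabla z^-=\mathrm H'F_\eta F^{-1}.
\]
For large $n$ we have $\Xi'\ge\xi_\infty-\Xi\ge\ell/4$ and $\mathrm H'\le1$. Hence
\[
|\curl z^+|\ge\Theta/16,\qquad|\curl z^-|\le C_*\Theta\ell+\Lambda^{C_*}.
\]
As $n\to\infty$, the first quantity tends to infinity and the ratio of the second to the first tends to zero. Since $\mathbf u=(z^++z^-)/2$ and $\mathbf b=(z^+-z^-)/2$, both $|\curl\mathbf u|$ and $|\curl\mathbf b|$ tend to infinity. This proves part (2) and completes the proof of Theorem \ref{main}. $\qquad\blacksquare$

\end{document}
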